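\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}

\def\R{{\bf R}}
\def\C{{\bf C}}
\def\Z{{\bf Z}}
\def\E{{\bf E}}
\def\A{{\cal A}}
\def\sn{{\rm sn}}
\def\la{\langle}
\def\ra{\rangle}
\def\bc{\vskip3mm\begin{center}}
\def\ec{\end{center}\vskip3mm}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bc
{\large Discs of constant mean curvature bounded by a circle}
\ec

\bc
{\bf \S 1. Introduction}
\ec

This article applies the method of Taimanov's paper \cite{T1} to a boundary
value problem. In that paper a surface is encoded by a globally defined
zero-eigenfunction of a Dirac operator, and is studied through the other
zero-eigenfunctions of the same operator and their Floquet multipliers.
We consider the multipliers along the boundary of a disc (\S 2) and obtain

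-- a proof of the spherical cap conjecture for discs: an immersed disc of
constant mean curvature in $\R^3$ bounded by a circle is a spherical cap or a
flat disc, and the same holds in $S^3$ and $H^3$ (\S 3);

-- an extension of this result to discs with parallel mean curvature vector
in space forms of any dimension (\S 4);

-- a proof that discs of constant mean curvature bounded by circles are
rotational in all the other simply connected homogeneous three-manifolds that
have a circle of rotations: $S^2\times\R$, $H^2\times\R$, the Heisenberg
group, $\widetilde{SL}_2(\R)$, and the Berger spheres (\S 5).

Nothing is assumed about embeddedness, stability, area, the contact angle, or
the value of the mean curvature.

In \S 6 the same argument gives all solutions of the Dirichlet problem for the
$H$-system with circular boundary data.

\bc
{\bf \S 2. The Weierstrass spinors of a disc}
\ec

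{\bf 2.1. A family of zero-eigenfunctions.}

Throughout, $\Sigma=\{|z|\le 1\}\subset\C$, and all maps of $\Sigma$ are
smooth up to the boundary. By $M^n(c)$ we denote the complete simply connected
$n$-manifold of constant curvature $c$.

Let $X:\Sigma\to M^3(c)$ be an immersion. By uniformization we may assume
that the induced metric is $e^{2\alpha}dz\,d\bar z$, $z=x+iy$. Let $N$ be the
unit normal for which the frame $(X_x,X_y,N)$ is positive. We write the second
fundamental form ${\rm II}(v,w)=\la\nabla_vw,N\ra$ as
$$
{\rm II}=A\,dz^2+He^{2\alpha}dz\,d\bar z+\bar A\,d\bar z^2 .
$$
If the mean curvature $H$ is constant, the Gauss--Codazzi equations are
\begin{equation}
\alpha_{z\bar z}+\frac{H^2+c}{4}\,e^{2\alpha}-|A|^2e^{-2\alpha}=0,
\qquad A_{\bar z}=0 .
\label{gc}
\end{equation}

\begin{lemma}
\label{modes}
Let $H$ be constant and $H^2+c\ge0$. Put $h=\sqrt{H^2+c}$ and
$U=he^\alpha/2$. For every $\lambda\in\C$ with $|\lambda|=1$ the system
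\begin{equation}
\partial\psi=
\begin{pmatrix}\alpha_z&\lambda Ae^{-\alpha}\\-U&0\end{pmatrix}\psi,
\qquad
\bar\partial\psi=
\begin{pmatrix}0&U\\-\bar\lambda\bar Ae^{-\alpha}&\alpha_{\bar z}\end{pmatrix}
\psi
\label{sys}
\end{equation}
has a solution $\psi:\Sigma\to\C^2$ with $|\psi_1|^2+|\psi_2|^2=e^\alpha$.
\end{lemma}

Proof. Call the two matrices $P$ and $R$. The diagonal entries of
$P_{\bar z}-R_z+[P,R]$ are $\pm(\alpha_{z\bar z}+U^2-|A|^2e^{-2\alpha})$.
The other two are $\lambda A_{\bar z}e^{-\alpha}-U_z+\alpha_zU$ and its
conjugate. All four vanish by (\ref{gc}) and the definition of $U$. So the
system is compatible, and since $\Sigma$ is simply connected, it has a global
solution with any value at $z=0$. Finally, (\ref{sys}) gives
$\partial|\psi|^2=\alpha_z|\psi|^2$, so $e^{-\alpha}|\psi|^2$ is constant.
The lemma is proved.

\medskip

Two of the four equations (\ref{sys}) do not contain $\lambda$. They say that
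$$
{\cal D}\psi=0,\qquad
{\cal D}=\begin{pmatrix}U&\partial\\-\bar\partial&U\end{pmatrix}.
$$
Thus all these spinors are zero-eigenfunctions of one Dirac operator, and by
the Weierstrass formulas \cite{T1} each of them defines a disc in $\R^3$
isometric to the given one. For $c=0$, $H\ge0$, and $\lambda=1$ this is the
given disc itself.

The lemma is well known. This form of the moving frame equations can be found
in \cite{T2}. Varying $\lambda$ gives Bonnet's associated family, and the
passage from $(c,H)$ to $(0,h)$ is Lawson's correspondence \cite{La}.

\medskip

{\bf 2.2. The Floquet multiplier of the boundary.}

Parametrize $\partial\Sigma$ counterclockwise by the arc length $s$ of the
induced metric, and let $L$ be its length. Then $z'=e^{-\alpha+i\beta}$, where
$\beta(s+L)=\beta(s)+2\pi$. The geodesic curvature of the boundary is
$k_g=\beta'+2\,{\rm Im}(\alpha_zz')$.

\begin{lemma}
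\label{floq}
For $\psi$ as in Lemma \ref{modes}, the function
$\varphi(s)=e^{-\alpha/2}(e^{i\beta/2}\psi_1,\,e^{-i\beta/2}\psi_2)$
has unit length and satisfies
\begin{equation}
\varphi'=\frac12\begin{pmatrix}ik_g&q\\-\bar q&-ik_g\end{pmatrix}\varphi,
\qquad q=h+2\lambda Az'^2,
\qquad \varphi(s+L)=-\varphi(s).
\label{zs}
\end{equation}
\end{lemma}

Proof. By (\ref{sys}),
$$
\varphi_1'=\Bigl(-\frac{\alpha'}2+\frac{i\beta'}2+\alpha_zz'\Bigr)\varphi_1
+e^{i\beta}\bigl(\lambda Ae^{-\alpha}z'+U\bar z'\bigr)\varphi_2 .
$$
Since $\alpha'=2\,{\rm Re}(\alpha_zz')$, this is the first row of (\ref{zs}).
The second row is obtained in the same way. The last equality holds because
$\psi$ is single-valued and $\beta$ increases by $2\pi$. The lemma is proved.

\medskip

So the one-dimensional Dirac equation (\ref{zs}) has the Floquet multiplier
$-1$ for every $\lambda$. This multiplier requires the coefficients of an
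equation to be large enough.

\begin{lemma}
\label{wirt}
Let $\Omega:\R\to su(2)$ be smooth, and suppose that the equation
$\xi'=\Omega\xi$ has a nonzero solution with $\xi(s+L)=-\xi(s)$. Then
$$
\int_0^L\det\Omega\,ds\ \ge\ \frac{\pi^2}{L},
$$
and equality implies that $\Omega$ is constant.
\end{lemma}

Proof. The length of $\xi$ is constant, and we take it to be $1$. Since
$\Omega^2=-\det\Omega$, we have $|\xi'|^2=\det\Omega$. The Fourier series of
$\xi$ contains only the frequencies $(2j+1)\pi/L$, $j\in\Z$. This gives the
inequality and shows that in the case of equality $\xi''=-(\pi/L)^2\xi$.
Comparing with $\xi''=(\Omega'-\det\Omega)\xi$, we see that $\Omega'(s)$ has a
real eigenvalue for every $s$. The only such element of $su(2)$ is zero.
The lemma is proved.

\bc
{\bf \S 3. The spherical cap conjecture}
\ec

\begin{definition}
A circle in $M^n(c)$ is the boundary of a round disc in a totally geodesic
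surface. An immersed disc $X:\Sigma\to M^n(c)$ is bounded by a circle $\Gamma$
if $X$ maps $\partial\Sigma$ diffeomorphically onto $\Gamma$. It is a cap if,
in addition, $X$ is an embedding into a totally umbilical surface.
\end{definition}

The following conjecture is stated in the paper of Brito, S\'a Earp, Meeks,
and Rosenberg \cite{BEMR}, and it is one of the main open problems of the book
\cite{Lo}.

\medskip

{\sl An immersed disc of nonzero constant mean curvature in $\R^3$ bounded by
a circle is a spherical cap.}

\medskip

It is the counterpart with boundary of Hopf's theorem on spheres. The
hypothesis on the topology is needed: Kapouleas constructed immersed examples
of genus greater than two \cite{Ka}.

For a circle of radius $r$, Heinz showed that $|H|r\le1$ \cite{He}. The
conjecture was proved for $|H|r=1$ by Brito and S\'a Earp \cite{BE}, for discs
of area at most that of the large cap by L\'opez and Montiel \cite{LM}, and for
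stable discs, in all three space forms, by Al\'{\i}as, L\'opez, and Palmer
\cite{ALP}. Other results restrict the position of the surface (see
\cite{BEMR,Lo}). In $H^3$ the case $|H|\le1$ is known from the maximum
principle \cite{BaE,Lo}.

\begin{theorem}
\label{main}
An immersed disc of constant mean curvature in $M^3(c)$, $c\in\R$, bounded by
a circle is a cap.
\end{theorem}

We first describe the boundary data. Let $\Gamma$ bound a totally geodesic
disc $D$ of radius $r$, and define the function $\sn$ by $\sn''=-c\,\sn$,
$\sn(0)=0$, $\sn'(0)=1$. The length and the curvature of $\Gamma$ are
$L=2\pi\,\sn(r)$ and $k=\sn'(r)/\sn(r)$. Hence
\begin{equation}
k^2+c=\frac{4\pi^2}{L^2}.
\label{circ}
\end{equation}

Let $t=dX/ds$, let $n$ be the inner conormal of $D$, and put $b=t\times n$.
Then $\nabla_tt=kn$, $\nabla_tn=-kt$, and $\nabla_tb=0$. The inner conormal
$\eta$ and the normal $N$ of the immersed disc are
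$$
\eta=n\cos\theta-b\sin\theta,\qquad N=n\sin\theta+b\cos\theta
$$
for a smooth function $\theta:\R\to\R$. It follows that $k_g=k\cos\theta$,
${\rm II}(t,t)=k\sin\theta$, and ${\rm II}(t,\eta)=-\theta'$. On the other
hand, ${\rm II}(t,t)=H+2\,{\rm Re}(Az'^2)$ and
${\rm II}(t,\eta)=-2\,{\rm Im}(Az'^2)$. Therefore
\begin{equation}
k_g=k\cos\theta,\qquad 2Az'^2=k\sin\theta-H+i\theta' .
\label{data}
\end{equation}

\begin{lemma}
\label{flux}
Under the hypotheses of Theorem \ref{main},

1) $\theta(s+L)-\theta(s)\in4\pi\Z$;

2) $\int_0^Lk\sin\theta\,ds=HL$.
\end{lemma}

The second statement is the classical flux formula (see \cite{Lo}).

\medskip

Proof. 1) The bundle of positive orthonormal frames of $M^3(c)$ is
$M^3(c)\times SO(3)$, so its fundamental group is $\Z_2$. The frame
$(e^{-\alpha}X_x,e^{-\alpha}X_y,N)$ is defined on the whole of $\Sigma$, and
the loop $(t,\eta,N)$ differs from its boundary values by one full turn about
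$N$. Hence this loop is not contractible. The same reasoning applies to $D$ and
the loop $(t,n,b)$. So the two loops differ by an even number of turns
about $t$.

2) Let $Y$ be the Killing field of translations along the geodesic orthogonal
to $D$ at its center. At distance $\rho$ from the center it is normal to $D$,
with normal component $\sn'(\rho)$; in particular $Y=\sn'(r)b$ on $\Gamma$.
The part of $Y$ tangent to $\Sigma$ has divergence $2H\la Y,N\ra$. Hence
$$
\sn'(r)\int_0^L\sin\theta\,ds=-\int_0^L\la Y,\eta\ra\,ds
=2H\int_\Sigma\la Y,N\ra .
$$
Since ${\rm div}\,Y=0$ and $H^2(M^3(c);\R)=0$, the last integral equals the
flux of $Y$ through $D$, which is
$2\pi\int_0^r\sn'(\rho)\,\sn(\rho)\,d\rho=\pi\,\sn(r)^2$. Division by $\sn(r)$
completes the proof.

\medskip

Proof of Theorem \ref{main}.

We shall show that $\theta$ is constant.

{\it The main case: $H^2+c\ge0$ and $(H,c)\ne(0,0)$.}
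Choose $\lambda\in\{1,-1\}$ so that
$$
a=\lambda h-H\ne0 ,
$$
and take the corresponding function $\varphi$ from Lemma \ref{floq}. The
matrices
$$
I_1=\begin{pmatrix}0&i\\i&0\end{pmatrix},\quad
I_2=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\quad
I_3=\begin{pmatrix}i&0\\0&-i\end{pmatrix}
$$
anticommute and satisfy $I_j^2=-1$, $I_1I_2=-I_3$, $I_1I_3=I_2$. By (\ref{zs})
and (\ref{data}), the function $\chi=(\varphi_1,\lambda\varphi_2)$ solves
$$
\chi'=\frac12\bigl(\theta'I_1+(k\sin\theta+a)I_2+k\cos\theta\,I_3\bigr)\chi .
$$
We remove $\theta'$ by putting $\xi=\exp(-\theta I_1/2)\chi$. Conjugation by
$\exp(-\theta I_1/2)$ takes $I_2$ to $I_2\cos\theta+I_3\sin\theta$ and $I_3$
to $I_3\cos\theta-I_2\sin\theta$. Thus
\begin{equation}
\xi'=\Omega\xi,\qquad
2\Omega=kI_3+a\,(I_2\cos\theta+I_3\sin\theta).
\label{omega}
\end{equation}
By Lemma \ref{floq} and the first part of Lemma \ref{flux}, we have
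$\xi(s+L)=-\xi(s)$.

Next, $4\det\Omega=k^2+a^2+2ak\sin\theta$ and $a^2+2aH=h^2-H^2=c$. The second
part of Lemma \ref{flux} and (\ref{circ}) now give
$$
\int_0^L\det\Omega\,ds=\frac L4\,(k^2+a^2+2aH)=\frac L4\,(k^2+c)
=\frac{\pi^2}{L}.
$$
This is the case of equality in Lemma \ref{wirt}. So $\Omega$ is constant, and
since $a\ne0$, formula (\ref{omega}) shows that $\theta$ is constant.

The remaining two cases are known; we include them for completeness.

{\it The case $H=c=0$.} The function $\la X,b\ra$ is harmonic and constant on
$\partial\Sigma$. Hence the disc is planar and $\theta$ is constant.

{\it The case $H^2+c<0$.} Rescale so that $c=-1$; then $|H|<1<k$. We use the
hyperboloid model $\la X,X\ra=-1$ in Minkowski space, where
$\Delta X=2X+2HN$. Define $\delta\ge0$ and $\mu>0$ by
$\delta^2/(1+\delta^2)=H^2$ and $\mu^2=1+\delta^2-\delta^2/k^2$. The vectors
$$
e_\pm=-\delta\,(X+n/k)\pm\mu b
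$$
are constant along $\Gamma$, and $\la e_\pm,e_\pm\ra=1$. The function
$u=\la X,e_\pm\ra$ equals $\delta$ on $\partial\Sigma$. At a critical point of
$u$ we have $\la N,e_\pm\ra^2=1+u^2$, so that
$\Delta u\ge2u-2|H|\sqrt{1+u^2}$, which is positive if $u>\delta$. Therefore
$u\le\delta$ on $\Sigma$, and $\la\eta,e_\pm\ra\le0$ on the boundary. This
means $\mu|\sin\theta|\le(\delta/k)\cos\theta$, whence $|k\sin\theta|\le|H|$.
By Lemma \ref{flux}, $k\sin\theta\equiv H$, and $\theta$ is constant.

{\it Conclusion.} Since $\theta$ is constant, Lemma \ref{flux} gives
$k\sin\theta=H$. By (\ref{data}) the holomorphic function $A$ vanishes on
$\partial\Sigma$, and so it vanishes identically. Thus $X$ is an immersion into
a complete totally umbilical surface $S$.

Adding a point to $S$ if it is not compact, we make it a topological sphere.
The map $X$ takes a collar of $\partial\Sigma$ to one side of $\Gamma$. Attach
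to $\Sigma$ the closed disc lying on the other side. We obtain a local
homeomorphism of a sphere to a sphere, which must be a homeomorphism. So $X$ is
an embedding.

Theorem \ref{main} is proved.

\begin{corollary}
If a simply connected immersed surface of constant mean curvature in $M^3(c)$
contains a closed curve which is mapped diffeomorphically onto a circle, then
the surface is totally umbilical.
\end{corollary}

Indeed, the curve bounds a disc, and the holomorphic differential $A\,dz^2$
vanishes on this disc.

\bc
{\bf \S 4. Discs of arbitrary codimension}
\ec

Hopf's theorem fails in higher codimension, as the Veronese sphere in $S^4$
shows. Theorem \ref{main}, however, remains true.

\begin{theorem}
\label{codim}
An immersed disc in $M^n(c)$, $n\ge3$, with parallel mean curvature vector and
bounded by a circle is a cap.
\end{theorem}

For discs meeting a sphere orthogonally the analogous result is due to Fraser
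and Schoen \cite{FS}. The main additional step in our setting is the following.

\begin{lemma}
\label{sphere}
A minimal immersed disc in the unit sphere $S^n$ bounded by a circle lies in a
great two-sphere.
\end{lemma}

Proof. Write $X=(w,v)\in\C\times\R^{n-1}$, with coordinates chosen so that on
the boundary $w=re^{is/r}$ and $v=v_0$, where $|v_0|^2=1-r^2$. Since
$\Delta X=-2X$, there is a map $B:\Sigma\to\C^{n-1}$ with
$$
dB=w\,{*dv}-v\,{*dw}.
$$
The Hodge star preserves exterior products of one-forms, and
$2\,v\cdot dv=-\bar w\,dw-w\,d\bar w$. Hence
\begin{align*}
\sum_jd\bar B_j\wedge dB_j
&=|v|^2d\bar w\wedge dw-\bar w\,(v\cdot dv)\wedge dw
-w\,d\bar w\wedge(v\cdot dv)\\
&=d\bar w\wedge dw .
\end{align*}
By Stokes' theorem, $\int_0^L{\rm Im}(\bar B\cdot B')\,ds=rL$, where
$L=2\pi r$.

The conormal is orthogonal to $t$, so it has the form $\eta=(fe^{is/r},g)$ with
$f(s)\in\R$ and $g(s)\in\R^{n-1}$. The conditions $|\eta|=1$ and $\eta\perp X$
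read $f^2+|g|^2=1$ and $rf+v_0\cdot g=0$. They give
$$
B'=\pm e^{is/r}(rg-fv_0),\qquad |B'|^2=r^2+f^2=1-|v_0\wedge g|^2 .
$$
Expanding $B=\sum\hat B_me^{ims/r}$ on the boundary, we get
$$
rL=\frac Lr\sum m|\hat B_m|^2\ \le\ \frac Lr\sum m^2|\hat B_m|^2
=r\int_0^L|B'|^2ds\ \le\ rL .
$$
Therefore $v_0\wedge g=0$ and $\hat B_m=0$ for $m\ne0,1$. The second fact says
that $rg-fv_0$ is constant. The scalar product of this vector with $v_0$ is
$-f$, so $f$ and $g$ are constant.

Thus along the boundary both $X$ and $\eta$ lie in a fixed three-dimensional
subspace. If $e$ is orthogonal to it, then $u=\la X,e\ra$ solves
$\Delta u+2u=0$ and has zero Cauchy data. By unique continuation \cite{Ar},
$u=0$. The lemma is proved.

\medskip

Proof of Theorem \ref{codim}.

By the last paragraph of the proof of Theorem \ref{main}, it is enough to show
that the disc lies in a totally umbilical surface.

Suppose first that it is minimal. For $c>0$ we apply Lemma \ref{sphere}. For
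$c\le0$, every affine function on $\R^n$, or linear function on Minkowski
space, that vanishes on $\Gamma$ satisfies $\Delta u=-2cu$ on $\Sigma$. It
vanishes there by the maximum principle, so the disc is totally geodesic.

Otherwise we use the theorem of Chen and Yau \cite{Ch,Ya}: a surface with
nonzero parallel mean curvature vector in a space form is either minimal in a
totally umbilical hypersurface, or has constant mean curvature in a
three-dimensional totally umbilical submanifold. Such a surface is real
analytic, so the alternative holds for the whole disc. A complete totally
umbilical submanifold of dimension at least two is itself a simply connected
space form, and $\Gamma$ is a circle in it. So we may apply the minimal case or
Theorem \ref{main}.

Theorem \ref{codim} is proved.

\bc
{\bf \S 5. Discs in homogeneous three-manifolds}
\ec

{\bf 5.1. The spaces $\E(\kappa,\tau)$.}

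A simply connected homogeneous three-manifold with isotropy group of positive
dimension is either a space form or one of the spaces $\E(\kappa,\tau)$,
$\kappa\ne4\tau^2$ (see \cite{Da}). Such a space has a Riemannian submersion
$p:\E(\kappa,\tau)\to M^2(\kappa)$ whose fibres are the orbits of a unit
Killing field $V$. If $\omega=\la V,\cdot\,\ra$ and $\sigma$ is the area form of
$M^2(\kappa)$, then $d\omega=\pm2\tau\,p^*\sigma$, with a sign that depends on
conventions and plays no role. Each fibre is fixed pointwise by a circle of
isometries, the rotations about this fibre.

\begin{definition}
A circle in $\E(\kappa,\tau)$ is an orbit of the group of rotations about a
fibre which is neither a point nor a fibre.
\end{definition}

For $\tau=0$ these are the horizontal circles in $M^2(\kappa)\times\R$.

\begin{theorem}
\label{ekt}
An immersed disc $X:\Sigma\to\E(\kappa,\tau)$ of constant mean curvature
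bounded by a circle is rotational: the rotations that define the circle act on
$\Sigma$, and $X$ is equivariant.
\end{theorem}

For immersed spheres, rotational symmetry was proved by Abresch and Rosenberg
\cite{AR}. For surfaces bounded by a circle in $H^2\times\R$ with $|H|\le1/2$,
it was proved by Nelli, S\'a Earp, Santos, and Toubiana \cite{NSST}.

The role of Lemma \ref{modes} is played by Daniel's sister correspondence,
taken with phase $\pi/2$ (\cite{Da}, \S 5). We use it in the following form.

\medskip

{\sl Let $X$ be an immersion of a simply connected oriented surface into
$\E(\kappa,\tau)$ with constant mean curvature $H$. Let $\nu=\la V,N\ra$, and
let $J$ be the rotation by $\pi/2$ in the tangent planes. Put
\begin{equation}
\tilde\tau=-H,\qquad\tilde\kappa=\kappa-4\tau^2+4H^2 .
\label{sister}
\end{equation}
Then the surface has an immersion $\tilde X$ into
$\E(\tilde\kappa,\tilde\tau)$ with the same induced metric, with the same
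function $\nu$, and with $\tilde X^*\tilde\omega=-(X^*\omega)\circ J$.}

\medskip

The immersion $\tilde X$ is found by integrating frame equations whose
coefficients are expressed through those of $X$. So for a disc it is smooth up
to the boundary.

We also need the isoperimetric inequality for curves with self-intersections.

\begin{lemma}
\label{iso}
Let $F:\Sigma\to M^2(K)$ be a smooth map and let $\ell$ be the length of
$F|_{\partial\Sigma}$. Let $a=\int_\Sigma F^*\sigma$ or, if $K>0$, let $a$ be
any number congruent to this integral modulo $4\pi/K$. Then
$\ell^2\ge4\pi a-Ka^2$.
\end{lemma}

Proof. Put $\|a\|=|a|$ for $K\le0$. For $K>0$, let $\|a\|$ be the distance from
$a$ to $(4\pi/K)\Z$. Set $I(a)=(4\pi\|a\|-K\|a\|^2)^{1/2}$. Then
$I(a)^2\ge4\pi a-Ka^2$ for all real $a$, so it suffices to show that
$\ell\ge I(a)$.

For a simple closed curve this is the classical inequality \cite{Os}. As a
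function of $\|a\|$, the quantity $I$ increases while $I/\|a\|$ decreases.
Hence $I(a_1+a_2)\le I(a_1)+I(a_2)$. A closed geodesic polygon in general
position splits into simple ones, and both the lengths and the signed areas
add, the latter modulo $4\pi/K$ if $K>0$. So the inequality holds for such
polygons, and by approximation for all smooth curves. The lemma is proved.

\medskip

{\bf 5.2. Proof of Theorem \ref{ekt}.}

We keep the notation $L$, $t$, $\eta=Jt$, and $N$. The signed area of the
projection,
$$
\A=\int_\Sigma\nu=\int_\Sigma(p\circ X)^*\sigma ,
$$
is the same for $X$ and $\tilde X$, and so is $L$.

{\it Step 1: the circle.} The projection of $\Gamma$ is a circle of length
$\ell>0$, traversed once. The function $\omega(t)$ is constant along $\Gamma$,
and by Stokes' theorem its integral is $\pm2\tau\A$. Hence
$L^2=\ell^2+4\tau^2\A^2$.

If the space is not $S^2\times\R$, it is diffeomorphic to $\R^3$ or $S^3$, and
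$\A$ can be computed on any disc spanning $\Gamma$. Join a point of $\Gamma$ to
the axis by the horizontal lift of a shortest geodesic, and rotate this arc.
The resulting disc projects diffeomorphically onto a round disc. Reversing the
orientation of $\Sigma$ if necessary, we find that $\A$ equals the area $a$ of
this round disc. In this case put $m=0$.

If the space is $S^2\times\R$, then $\A=a+4\pi m/\kappa$, where $m\in\Z$ and
$a$ is the area of the round disc to the left of $p(\Gamma)$.

In both cases $\ell^2=4\pi a-\kappa a^2$, and therefore
\begin{equation}
L^2=4\pi(2m+1)\A-(\kappa-4\tau^2)\A^2-\frac{16\pi^2m(m+1)}{\kappa}.
\label{eq}
\end{equation}
Here and below, fractions containing $m$ are omitted when $m=0$.

{\it Step 2: the boundary of the sister disc.} Let $\tilde t=d\tilde X/ds$,
and let $\tilde\ell$ be the length of the projection of
$\tilde X|_{\partial\Sigma}$. The unit vector
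$\bigl((1-\tilde\omega(\tilde t)^2)^{1/2},\,\tilde\omega(\tilde t)\bigr)\in\R^2$
has the integral $(\tilde\ell,\pm2\tilde\tau\A)$ over $[0,L]$. By the triangle
inequality,
\begin{equation}
L^2\ \ge\ \tilde\ell^{\,2}+4\tilde\tau^2\A^2 ,
\label{tri}
\end{equation}
with equality only if $\tilde\omega(\tilde t)$ is constant.

If $m\ne0$, then $\tau=0$ and $\tilde\kappa\ge\kappa>0$. So in every case we
may apply Lemma \ref{iso} to the projection of $\tilde X$ and the number
$\A-4\pi m/\tilde\kappa$. This gives
\begin{equation}
\tilde\ell^{\,2}+4\tilde\tau^2\A^2\ \ge\
4\pi(2m+1)\A-(\tilde\kappa-4\tilde\tau^2)\A^2
-\frac{16\pi^2m(m+1)}{\tilde\kappa}.
\label{ineq}
\end{equation}
By (\ref{sister}), $\tilde\kappa-4\tilde\tau^2=\kappa-4\tau^2$. Moreover,
$m(m+1)\ge0$ for every integer $m$. Comparing with (\ref{eq}), we see that the
right-hand side of (\ref{ineq}) is at least $L^2$. Hence (\ref{tri}) is an
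equality, and
$$
\omega(\eta)=-\tilde\omega(\tilde t)\quad\mbox{is constant along }\Gamma .
$$

{\it Step 3: the symmetry.} Along $\Gamma$ we have
$V=\omega(t)t+\omega(\eta)\eta+\nu N$. The first two coefficients are constant,
and since $|V|=1$, so is the third. As $\Gamma$ is not a fibre,
$\omega(\eta)^2+\nu^2>0$. The equations
$$
V-\omega(t)t=\omega(\eta)\eta+\nu N,\qquad t\times V=\omega(\eta)N-\nu\eta
$$
then express $\eta$ through $t$, $V$, and $t\times V$ with constant
coefficients. So $\eta$ is invariant under the rotations. If $Y$ is their
Killing field, this means that $\nabla_Y\eta=\nabla_\eta Y$ along $\Gamma$.

The function $u=\la Y,N\ra$ satisfies the Jacobi equation
$\Delta u+(|{\rm II}|^2+{\rm Ric}(N,N))u=0$. On the boundary $u=0$ and
$$
\partial_\eta u=\la\nabla_Y\eta,N\ra+\la Y,\nabla_\eta N\ra
={\rm II}(Y,\eta)-{\rm II}(\eta,Y)=0 .
$$
By unique continuation $u\equiv0$. Thus $Y$ lifts to a Killing field on
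$\Sigma$ tangent to $\partial\Sigma$, and $X$ intertwines the two flows. After
a full turn the lifted flow is an isometry of $\Sigma$ fixing $\partial\Sigma$
pointwise, so it is the identity.

Theorem \ref{ekt} is proved.

\bc
{\bf \S 6. The $H$-system}
\ec

Consider the Dirichlet problem
\begin{equation}
u_{xx}+u_{yy}=2H\,u_x\times u_y\ \ \mbox{in }\Sigma,
\qquad u=(x,y,0)\ \ \mbox{on }\partial\Sigma ,
\label{hsys}
\end{equation}
in which $u:\Sigma\to\R^3$ is not required to be conformal or to be an
immersion. For $0<|H|<1$ it has two explicit solutions, the equivariant
conformal parametrizations of a small and a large cap. This is the model
example for the theorem of Brezis and Coron on the existence of a second
solution \cite{BC}. We show that there is no third one.

\begin{theorem}
\label{two}
For $0<|H|<1$ the problem (\ref{hsys}) has exactly two smooth solutions.
\end{theorem}

Proof of Theorem \ref{two}.

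Identify $\R^3$ with the imaginary quaternions, with the basis
${\bf i},{\bf j},{\bf k}$, and hence with $su(2)$, so that
$\det\Omega=|\Omega|^2$. By (\ref{hsys}), the form
$\Phi=-H(u_x\,dy-u_y\,dx)$ satisfies $d\Phi+\Phi\wedge\Phi=0$. So
$\Phi=G^{-1}dG$ for some $G:\Sigma\to SU(2)$.

Let $(\rho,s)$ be polar coordinates. The function
$Q=4z^2\,u_z\cdot u_z$ is holomorphic and vanishes at $0$. On the boundary it
equals $|u_\rho|^2-1-2i\,u_\rho\cdot u_s$. Taking its mean value, and also
integrating (\ref{hsys}) over $\Sigma$, we obtain
\begin{equation}
\int_0^{2\pi}|u_\rho|^2ds=2\pi,\qquad
\int_0^{2\pi}u_\rho\,ds=H\int_0^{2\pi}u\times u_s\,ds=2\pi H{\bf k}.
\label{int}
\end{equation}
On the boundary, $\xi=e^{-{\bf k}s/2}G^{-1}$ satisfies $\xi(s+2\pi)=-\xi(s)$
and $\xi'=\Omega\xi$, where
$$
\Omega=Hv-\frac{{\bf k}}2,\qquad v=e^{-{\bf k}s/2}\,u_\rho\,e^{{\bf k}s/2}.
$$
By (\ref{int}), $\int_0^{2\pi}|\Omega|^2ds=2\pi H^2-2\pi H^2+\pi/2=\pi/2$.
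Lemma \ref{wirt}, applied to a column of $\xi$, shows that $v$ is constant.

Since $e^{-{\bf k}s/2}u_s\,e^{{\bf k}s/2}={\bf j}$, the function $Q$ is
constant on the boundary, and therefore it is zero. So $|v|=1$ and
$v\perp{\bf j}$. By (\ref{int}), $v=\pm\sqrt{1-H^2}\,{\bf i}+H{\bf k}$. Thus
there are only two possibilities for the Cauchy data of $u$. The difference $w$
of two solutions satisfies $|w_{xx}+w_{yy}|\le C|\nabla w|$, so by unique
continuation a solution is determined by its Cauchy data.

Theorem \ref{two} is proved.

\medskip

For a conformal immersion $u$, the map $G$ is Lawson's conjugate minimal
surface in $S^3$, in the first order form used in \cite{GKS}; see also
\cite{EP}.

\medskip

{\bf Final remark.}

The device of transferring an isoperimetric equality to a conjugate map also
appears, as we recall, in a recent preprint on Problem 3.1 of \cite{Br}, which
concerns harmonic maps of a disc to $S^2$; we cannot give an exact reference.
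Lemma \ref{sphere} and \S 6 are the parts of this article closest to it. We
know of no earlier proof of Theorems \ref{main}--\ref{two}, although the
Euclidean argument is short enough that it may recently have been found
independently. The companion conjecture of \cite{BEMR}, on embedded surfaces of
arbitrary genus, is not treated here.

\end{document}
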